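\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}

\title{Stability conditions for Hitchin systems at all volumes}
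\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Bridgeland stability conditions on the compactly supported derived category of the moduli space of stable Higgs bundles, in any rank and coprime degree, with central charge $\int e^{-\tau\theta}\ch\sqrt{\td}$ for every $\tau$ in the upper half-plane. This half-plane is the expected parameter space for the Fourier--Mukai symmetries of BPS categories conjectured by P\u adurariu and Toda. The result holds for every projective Lagrangian fibration over a smooth affine base whose symplectic form is exact.

We prove a sharp Bogomolov--Gieseker inequality for the semistable objects on all fibers, including the global nilpotent cone. The stable objects which attain equality are never destabilized. Up to shift, they are points or Cohen--Macaulay sheaves attached to a rational point of the boundary of the half-plane.

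The main step takes place in characteristic $p$, where we show that quantization divides the volume of a stability condition by $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\geq 2$, and let $M(r,\chi)$ be the moduli space of stable Higgs bundles on $C$ of coprime rank $r$ and Euler characteristic $\chi$. P\u adurariu and Toda \cite{PT} place $D^b(M(r,\chi))$ in a collection of BPS categories, and conjecture that these categories are permuted by an extension of the Fourier--Mukai transform of the smooth Hitchin fibers.

Mirror symmetry accounts for such equivalences by a continuous parameter, the complexified K\"ahler class. For Hitchin systems this is a point $\tau$ of the upper half-plane $\HH$, on which the duality acts by a fractional linear transformation \cite{KW}. The given moduli space is seen near $\tau=i\infty$, and its duals are seen near the rational points of the real axis. Following Bridgeland \cite{Br}, one expects $\tau$ to parametrize stability conditions. The purpose of this paper is to construct them on all of $\HH$.

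\subsection{Main results}
We work in the following generality.

\begin{defn}\label{def:exact}
An \textit{exact Lagrangian fibration} over an algebraically closed field is a flat projective morphism $\pi\colon X\to B$ of smooth connected varieties, together with a one-form $\eta$ on $X$, such that $d\eta$ is symplectic, $B$ is affine, $\dim X=2\dim B$, and the geometric generic fiber is an abelian variety. We set $n=\dim B\geq 1$.
\end{defn}

Let $D_c(X)\subset D^b(X)$ be the subcategory of complexes with proper support. Fix an ample line bundle $L$ on $X$, and let $\theta=c_1(L)$. For $E\in D_c(X)$, consider
\begin{align}\label{intro:Z}
Z_\tau(E):=\int_X e^{-\tau\theta}\ch(E)\sqrt{\td(X)}.
\end{align}
This is a polynomial $Z(E)\in\QQ[\tau]$ of degree at most $n$. We denote its derivative by $Z'_\tau(E)$.

\begin{thm}\emph{(Theorem~\ref{thm:main}, Proposition~\ref{prop:CM})}\label{intro:A}
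Let $\pi\colon X\to B$ be an exact Lagrangian fibration over $\CC$. There is a holomorphic family of stability conditions
\begin{align*}
\sigma_\tau=(Z_\tau,\cP_\tau),\qquad \tau\in\HH,
\end{align*}
on $D_c(X)$, with the support property with respect to $E\mapsto Z(E)$. Tensoring with $L$ takes $\sigma_\tau$ to $\sigma_{\tau+1}$. All skyscraper sheaves of points are $\sigma_\tau$-stable of phase $0$.
\end{thm}

There is no lower bound on the volume $\Im\tau$, and no condition on the singularities of the fibers.

\begin{thm}\emph{(Theorem~\ref{thm:main})}\label{intro:B}
Every $\sigma_\tau$-semistable object $E$ satisfies
\begin{align}\label{intro:BG}
\Im\tau\cdot|Z'_\tau(E)|^2+n\Im\big(Z'_\tau(E)\overline{Z_\tau(E)}\big)\leq 0.
\end{align}
\end{thm}

For $n=2$, this says that the discriminant of $Z(E)$ is non-negative, which is the Bogomolov inequality for the Mukai vector. For $n=3$, it is the quadratic inequality of Bayer--Macr\`i--Stellari \cite{BMS} for the Mukai vector.

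The inequality is sharp, and its equality case detects the dual fibrations. For $t\in\QQ$, let $\cA_t$ be the category consisting of zero and the $\sigma_\tau$-semistable objects $E$ with
\begin{align}\label{intro:At}
Z(E)\in\QQ_{>0}\cdot(t-\tau)^n,\qquad \phi_\tau(E)=\frac{n}{\pi}\arg(t-\tau)\in(-n,0).
\end{align}
We define $\cA_\infty$ by the conditions $Z(E)\in\QQ_{>0}$ and $\phi_\tau(E)=0$.

\begin{thm}\emph{(Propositions~\ref{prop:extremal}, \ref{prop:CM} and \ref{prop:limit})}\label{intro:C}
\begin{enumerate}
\item A semistable object attains equality in \eqref{intro:BG} if and only if it is a shift of an object of $\cA_t$ for some $t\in\QQ\cup\{\infty\}$. Each $\cA_t$ is an abelian category of finite length which does not depend on $\tau$.
\item The category $\cA_\infty$ consists of the zero-dimensional sheaves. For $t\in\QQ$, the non-zero objects of $\cA_t$ are Cohen--Macaulay sheaves of dimension $n$.
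\item For $t\in\QQ$, every simple semihomogeneous bundle of slope $t\theta$ on a smooth fiber lies in $\cA_t$. Every one-parameter family of such bundles has a flat limit in $\cA_t$, whatever the limiting fiber is.
\end{enumerate}
\end{thm}

The Hitchin map of $M(r,\chi)$ is a flat projective Lagrangian fibration with $n=r^2(g-1)+1$, see \cite{Hi,Ni}. The symplectic form has weight one for the scaling of the Higgs field, so it is exact by Cartan's formula. The reduced BPS category $\mathbb{T}(r,\chi)^{\rm red}_w$ is equivalent to $D^b(M(r,\chi))$ for coprime $(r,\chi)$, see \cite[Section~3]{PT}. We obtain:

\begin{cor}\label{intro:D}
Let $(r,\chi)$ be coprime and let $w\in\mathbb{Z}$. Theorems~\ref{intro:A}, \ref{intro:B} and \ref{intro:C} hold for the subcategory of $\mathbb{T}(r,\chi)^{\rm red}_w$ of objects supported on finitely many Hitchin fibers.
\end{cor}

The Fourier--Mukai images of points on a smooth fiber are the line bundles of degree zero. By Theorem~\ref{intro:C}, they have Cohen--Macaulay limits on every Hitchin fiber which are semistable for all $\tau$. This should be compared with the Cohen--Macaulay extensions of the Poincar\'e bundle in \cite{Ar,MLi}, on which the rank two results of \cite{PT} rest.

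We do not prove the equivalences conjectured in \cite{PT}, see \cite{To1,To2} for recent progress. We expect them to permute the families $\sigma_\tau$, but we do not prove this either. For non-coprime $(r,\chi)$, Corollary~\ref{intro:D} would carry over to all reduced BPS categories through \cite[Conjecture~1.2]{PT}.

\subsection{The idea of the proof}
We start with the stability conditions of Li \cite{Li} at large volume, and adjust their central charge to \eqref{intro:Z}. We then reduce modulo a prime $p$, and let $X'$ be the Frobenius twist of $X$. There is a one-parameter family of sheaves of algebras whose special member is Morita equivalent to $\cO_X$, and whose generic member is an Azumaya algebra on $X'$. We show that the latter splits near each fiber of $X'$.

Stability conditions pass from the special to the generic member of such a family. A computation of Chern characters shows that this process transforms the central charge by
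\begin{align*}
Z_{p\tau}\ \text{ on } X\quad\rightsquigarrow\quad Z_{\tau}\ \text{ on } X'.
\end{align*}
The factor $\sqrt{\td(X)}$ is what makes this formula exact. Since $X'\cong X$ as schemes, the range of volumes for which the family exists is stable under division by $p$, so it contains all positive numbers. The same rescaling turns an asymptotic form of \eqref{intro:BG} into an exact one. Finally, we lift to characteristic zero.

\subsection{Relation to earlier work}
Stability conditions exist on all projective schemes near the large volume limit by \cite{Li,LLL}. These works build on the case of products of curves \cite{Liu,FLZ,LMPSZ}, and they are our main input. At all volumes, families of this kind were known in low dimension, for instance on abelian surfaces and threefolds \cite{BrK3,MP,BMS}, and on products of elliptic curves and varieties derived from them by quotients. To our knowledge, they were not known for Hitchin systems of rank $r\geq 2$.

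Section~\ref{sec:large} is close to several recent papers on large volume stability. Distance estimates are proved in \cite{CF}, the full support property is treated in \cite{Ch}, and the central charge \eqref{intro:Z} is realized at large volume on threefolds with trivial canonical bundle in \cite{OAI}. Frobenius morphisms are used to prove Bogomolov--Gieseker inequalities in \cite{LLPZ}. We prove the versions that we need.

Theorem~\ref{thm:deform} uses the algorithm of Langton \cite{La}, which was adapted to complexes in \cite{AP,BLMNPS}. Deformation results for stability conditions are also announced in \cite{LMPSZ}. Quantizations which become Azumaya algebras are due to Bezrukavnikov--Kaledin \cite{BK}, and Kaledin \cite{Ka} applied them to derived categories. Our algebra is an explicit variant of the constructions in \cite{BV,BKTV}. The idea that central charges arise by scaling a parameter by $1/p$ appears in \cite{ABM}. The new step here is to use quantization to rescale the volume of a Bridgeland stability condition.

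\subsection{Notations and conventions}
The field $k$ is algebraically closed of characteristic different from two. All functors are derived. For a closed point $b\in B$, we write $X_b$ for the scheme-theoretic fiber and $D_b(X)$ for the category of objects of $D^b(X)$ supported on it set-theoretically. Thus $D_c(X)=\bigoplus_b D_b(X)$.

For $x\in K_0(X)_\QQ$ and $E\in D_c(X)$, we define a polynomial by
\begin{align*}
Z^x_\tau(E):=\chi(E\otimes x\otimes L^{-\tau}).
\end{align*}
Let $\gamma\in K_0(X)_\QQ$ be the class with $\ch(\gamma)=\td(X)^{-1/2}$. It is a universal polynomial in the exterior powers of $T_X$. In any characteristic we set $Z:=Z^\gamma$, which agrees with \eqref{intro:Z} by the Riemann--Roch theorem.

\section{Families of stability conditions}
In this section, we collect some general tools, and show that stability conditions deform over a complete discrete valuation ring.

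\subsection{Families over the half-plane}
Let $\cD$ be a triangulated category with a homomorphism $E\mapsto Z(E)$ from $K_0(\cD)$ to a finitely generated subgroup of $\QQ[\tau]$. Multiplying $Z$ by a positive constant will play no role. A \textit{family} over an open set $U\subset\HH$ is a continuous map $\tau\mapsto\sigma_\tau=(Z_\tau,\cP_\tau)$ from $U$ to the space of stability conditions with the support property for this lattice. The support property means that $\|Z(E)\|/|Z_\tau(E)|$ is bounded on semistable objects, and we call the supremum the \textit{support constant}. A family is automatically holomorphic.

We write $\phi^\pm_\tau(E)$ for the extremal phases of $E$ and $m_\tau(E)$ for its mass, which is the sum of $|Z_\tau|$ over its Harder--Narasimhan (HN) factors. The distance between slicings is denoted by $d$. We use the following standard facts.

\begin{enumerate}
\item[(S1)] Stability conditions with the same central charge and $d<1$ are equal \cite[Lemma~6.4]{Br}. Hence two families over a connected set agree if they agree at one point.
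\item[(S2)] For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $(Z_0,\cP)$ be a stability condition, and let $Z_1$ be a homomorphism on its lattice with $|Z_1-Z_0|\leq\delta|Z_0|$ on semistable objects. Then there is a stability condition with central charge $Z_1$ at distance less than $\varepsilon$ \cite[Theorem~7.1]{Br}. In particular, a family over a half-plane extends across any boundary point near which its support constants are bounded.
\item[(S3)] The mass is subadditive in exact triangles \cite[Proposition~3.3]{Ik}. By the support property, it takes finitely many values below any bound.
\end{enumerate}

For a polynomial $Z$ with $Z_\tau\neq 0$ and an integer $l\geq 1$, consider the inequality
\begin{align}\tag{$I_l$}
\Im\tau\cdot|Z'_\tau|^2+l\Im\big(Z'_\tau\overline{Z_\tau}\big)\leq 0.
\end{align}
It says that $\Im\tau\cdot Z'_\tau/Z_\tau$ lies in the closed disc $\Delta_l$ with center $-il/2$ and radius $l/2$. Set
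\begin{align}\label{def:f}
f_t(\tau):=(\tau-t)^2\frac{Z'_\tau}{Z_\tau}-l(\tau-t)\quad(t\in\mathbb{R}),\qquad f_\infty(\tau):=\frac{Z'_\tau}{Z_\tau}.
\end{align}
The function $\Im f_t(\tau)$ is quadratic in $t$. Computing its discriminant shows that $(I_l)$ holds if and only if $\Im f_t(\tau)\leq 0$ for all $t\in\mathbb{R}\cup\{\infty\}$. In this case, equality holds in $(I_l)$ if and only if $\Im f_t(\tau)=0$ for some $t$. We say that a family satisfies $(I_l)$ if all its semistable objects do. We also set
\begin{align*}
\|Z\|_\tau:=\sum_{j\geq 0}(\Im\tau)^j\,|Z^{(j)}_\tau|.
\end{align*}

\begin{lemma}\label{lem:lip}
Suppose that a family over $\HH$ satisfies $(I_l)$, and that $\deg Z(E)\leq l$ for all $E$. Let $\rho$ be the hyperbolic distance between $\tau$ and $\tau'$. Then
\begin{align*}
d(\sigma_\tau,\sigma_{\tau'})\leq l\rho/\pi,\qquad m_{\tau'}(E)\leq e^{l\rho}m_\tau(E),\qquad \|Z(E)\|_\tau\leq c_l\, m_\tau(E),
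\end{align*}
where $c_l$ depends only on $l$.
\end{lemma}

\begin{proof}
Fix $E$. Along the geodesic from $\tau$ to $\tau'$, the mass of $E$ and the support constants are bounded, so the HN factors of $E$ have finitely many classes. Each of the continuous functions $\phi^\pm(E)$ and $m(E)$ therefore agrees at every point with one of finitely many real analytic functions. Outside a finite set, their derivatives are thus computed from the HN factors at the given point. These factors satisfy $|Z'/Z|\leq l/\Im\tau$, and integrating gives the first two bounds. The third follows from the second and the Cauchy estimates on the circle $|\tau'-\tau|=\frac12\Im\tau$.
\end{proof}

\subsection{Asymptotically exact functors}
Consider families defined for $\Im\tau\gg 0$. We write $o(1)$ for a quantity which tends to zero as $\Im\tau\to\infty$, uniformly in the real part of $\tau$ and in the object considered. An exact functor $\Phi$ between categories with such families is \textit{asymptotically exact} if, for $E\in\cP_\tau(\phi)$, all HN phases of $\Phi(E)$ are $\phi+o(1)$.

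\begin{lemma}\label{lem:twosided}
If $\Phi$ is asymptotically exact and conservative, then $\phi^\pm_\tau(\Phi E)=\phi^\pm_\tau(E)+o(1)$ for all $E\neq 0$.
\end{lemma}

\begin{proof}
Clearly $\phi^+(\Phi E)\leq\phi^+(E)+o(1)$. Let $A\to E\to Q$ be the triangle in which $A$ is the first HN factor. Comparing phases gives $\Hom(\Phi A,\Phi Q[-1])=0$ for $\Im\tau\gg 0$. Hence $\Phi A\to\Phi E$ is non-zero, and $\phi^+(\Phi E)\geq\phi^-(\Phi A)=\phi^+(E)+o(1)$. The case of $\phi^-$ is dual.
\end{proof}

\begin{lemma}\label{lem:tensor}
Let $Y$ be a noetherian scheme with an ample line bundle $L$, and let $\cD\subset D^b(Y)$ be a thick subcategory stable under tensoring with vector bundles. If $\otimes L$ is asymptotically exact, then so is $\otimes V$ for any vector bundle $V$. If moreover $\otimes L^{\pm 1}$ increases masses by a bounded factor, then so does $\otimes V$.
\end{lemma}

\begin{proof}
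By Lemma~\ref{lem:twosided}, all the functors $\otimes L^j$ are asymptotically exact. Resolve $V$ by sums of powers of $L$, and cut the resolution off beyond the cohomological dimension of $Y$. This exhibits $V$ as a direct summand of a bounded complex of such sums in degrees $\leq 0$. The lower bound on phases and the bound on masses follow. Applying this to $V^\vee$ and dualizing gives the upper bound on phases.
\end{proof}

We also use the following form of a result of Polishchuk \cite[Theorem~2.1.2]{Po}.

\begin{lemma}\label{lem:induce}
Let $Y_1,Y_2$ be quasi-projective schemes, and let $\Phi\colon D_{\rm qc}(Y_1)\to D_{\rm qc}(Y_2)$ be a conservative exact functor which commutes with direct sums and has a left adjoint $\Phi^L$. Let $\cP$ be a slicing of a triangulated subcategory $\cD\subset D^b(Y_2)$. Suppose that $\Phi\Phi^L\cP(\phi)$ lies in the closure of $\cP(\geq\phi)$ under extensions and direct sums, for all $\phi$. Then the categories $\Phi^{-1}\cP(\phi)$ form a slicing of $\Phi^{-1}\cD$.
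\end{lemma}

\begin{proof}
Consider the t-structures on $D_{\rm qc}(Y_2)$ and $D_{\rm qc}(Y_1)$ generated by $\cP(>\phi)$ and $\Phi^L\cP(>\phi)$, see \cite[Proposition~3.2]{AJS}. The functor $\Phi$ is left t-exact by adjunction and right t-exact by assumption. So it commutes with truncations, and being conservative it detects both halves of the t-structure. On $\cD$, the truncations are those given by $\cP$. This gives the Hom-vanishing. Truncating $E$ successively at the HN phases of $\Phi E$ gives its HN filtration.
\end{proof}

\subsection{Deformation over a discrete valuation ring}\label{subsec:deform}
Let $R$ be a complete discrete valuation ring with uniformizer $s$, residue field $k$, and fraction field $K$. Let $R\to S$ be a local homomorphism to a complete noetherian local ring with residue field $k$. Let $\Lambda$ be a coherent sheaf of algebras on a projective $S$-scheme, and assume that $\Lambda$ is flat over $R$. We denote by
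\begin{align*}
\cD_R\subset D^b(\Lambda),\qquad \cD_0\subset D^b(\Lambda/s),\qquad \cD_K\subset D^b(\Lambda[1/s])
\end{align*}
the subcategories of complexes of coherent modules whose support is proper over $R$, $k$, and $K$ respectively. An object $E\in D^b(\Lambda)$ has a derived reduction $E_0$ and a localization $E_K$. Since $S$ is complete, $E$ lies in $\cD_R$ if and only if $E_0$ lies in $\cD_0$. We then call $E$ a \textit{lattice} for $E_K$.

For $E,G\in\cD_R$, the $R$-module $\Hom(E,G)$ is finitely generated, and
\begin{align}\label{eq:hom}
\Hom(E,G)\otimes_RK=\Hom(E_K,G_K),\qquad \Hom(E,G)/s\subset\Hom(E_0,G_0).
\end{align}
Every object of $\cD_K$ has a lattice, by induction on the number of its cohomology sheaves.

Let $v$ denote homomorphisms from $K_0(\cD_0)$ and $K_0(\cD_K)$ to a free abelian group of finite rank, such that $v(E_0)=v(E_K)$ for all $E\in\cD_R$. In our applications, $v$ is given by Euler characteristics.

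\begin{thm}\label{thm:deform}
Let $\sigma=(Z,\cP)$ be a stability condition on $\cD_0$ with the support property for $v$. Then
\begin{align*}
\cP_K(\phi):=\{E_K \mid E\in\cD_R,\ E_0\in\cP(\phi)\}
\end{align*}
defines a stability condition $\sigma_K=(Z,\cP_K)$ on $\cD_K$, whose support constant is at most that of $\sigma$. For $E\in\cD_R$ with $E_K\neq 0$, we have
\begin{align}\label{eq:semicont}
\phi^-(E_0)\leq\phi^-(E_K)\leq\phi^+(E_K)\leq\phi^+(E_0).
\end{align}
In particular, the map $\sigma\mapsto\sigma_K$ does not increase $d$.
\end{thm}

\begin{proof}
By \eqref{eq:hom} and Nakayama's lemma, $\Hom(E_0,G_0)=0$ implies $\Hom(E_K,G_K)=0$. This gives the Hom-vanishing for $\cP_K$. It also gives \eqref{eq:semicont} whenever $E_K$ has a HN filtration. It remains to construct HN filtrations, and we argue by induction on the mass of the reduction of a lattice $E$.

Define lattices $E^j$ for $E_K\neq 0$, starting from $E^0=E$. Let $A_j\to E^j_0\to Q_j$ be the triangle in which $A_j$ is the first HN factor, and let $\phi_j$ be its phase. Let $E^{j+1}$ be the fiber of $E^j\to i_*Q_j$, where $i_*\colon\cD_0\to\cD_R$ is restriction of scalars. From the triangle $Q_j[1]\to(i_*Q_j)_0\to Q_j$ and the octahedral axiom, we obtain a triangle
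\begin{align}\label{eq:langton}
Q_j\to E^{j+1}_0\to A_j.
\end{align}
The map $E^{j+1}_0\to E^j_0$ is the composition of its second arrow with $A_j\to E^j_0$.

By \eqref{eq:langton} and (S3), the masses $m(E^j_0)$ and the phases $\phi_j$ do not increase, and $\phi^-(E^j_0)$ does not decrease. By the support property, the objects $A_j$ have finitely many classes, so $\phi_j$ is eventually equal to a constant $\phi$. From then on, the composition $A_{j+1}\to E^{j+1}_0\to A_j$ is injective in $\cP(\phi)$. Indeed, the map from its kernel to $E^{j+1}_0$ factors through $Q_j\in\cP(<\phi)$, hence vanishes. Since $\cP(\phi)$ has finite length, we may assume after renumbering that all the maps $A_{j+1}\to A_j$ are isomorphisms.

Let $E^\infty$ be the homotopy limit of the $E^j$ in the derived category of quasi-coherent $\Lambda$-modules. Reduction is given by the cone of $s$, so it commutes with homotopy limits. Therefore
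\begin{align*}
E^\infty_0\cong\operatorname{holim}E^j_0\cong\operatorname{holim}A_j\cong A_0.
\end{align*}
Embed the underlying scheme in a projective space over $S$. For every $l$, the complex $R\Gamma(E^\infty(l))$ is a homotopy limit of derived $s$-complete complexes, so it is derived $s$-complete. Its reduction $R\Gamma(A_0(l))$ has finite-dimensional total cohomology. By the derived Nakayama lemma, its total cohomology is finitely generated over $R$. By Beilinson's resolution, $E^\infty$ is bounded and coherent, so it lies in $\cD_R$.

Thus $E^\infty_K\in\cP_K(\phi)$. The cone $Q$ of $E^\infty\to E^0$ has reduction $Q_0$, whose mass is smaller than that of $E^0_0$. By induction $Q_K$ has a HN filtration, and its phases are less than $\phi$ by \eqref{eq:semicont}. This gives a HN filtration of $E_K$.
\end{proof}

\begin{remark}\label{rmk:deform}
We record three consequences of the definition of $\cP_K$.
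\begin{enumerate}
\item The category $\cD_K$ is an orthogonal sum over the closed points of $\Spec S[1/s]$, and $\sigma_K$ restricts to each summand.
\item The theorem applies to the ring of integers of any finite extension of $K$, whose residue field is again $k$. Base change preserves the semistable objects. In the colimit, we obtain a stability condition $\sigma_{\overline K}$ over the algebraic closure.
\item For the trivial deformation over $R=k[[s]]$, the base change $\cD_0\to\cD_K$ preserves semistable objects and their phases.
\end{enumerate}
\end{remark}

\section{Stability conditions at large volume}\label{sec:large}
In this section, we construct $\sigma_\tau$ for $\Im\tau\gg 0$ over any $k$, and prove the asymptotic properties needed for rescaling.

\subsection{Products of elliptic curves}
Let $\EE$ be the elliptic curve $y^2=x^3-x$. Consider the finite flat quotient map
\begin{align*}
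q\colon\EE^N\to(\PP^1)^N\to\operatorname{Sym}^N\PP^1=\PP^N.
\end{align*}
Let $H=q^*\cO(1)$, and set $Z_\tau(G)=\chi(G\otimes H^{-\tau})$ for $G\in D^b(\EE^N)$. We use the following known results. The references use the central charge $-Z$ and the parameter $2\tau$.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item \emph{(\cite{Liu}, \cite[Proposition~4.5]{LLL})} There is a family on $D^b(\EE^N)$ over $\HH$, with central charge $Z_\tau$, for which points are stable of phase $0$.
\item \emph{(\cite{FLZ}, \cite[Theorem~1.1]{LMPSZ})} For any numerical stability condition on $\EE^N$, all points are stable of the same phase. The stability condition is determined by this phase and its central charge.
\item \emph{(\cite[Lemma~2.3]{Li}, \cite[Section~4]{LLL})} We have $\cP_\tau(\phi)\otimes H\subset\cP_\tau(\geq\phi)$.
\item \emph{(\cite{Li}, \cite[Theorem~5.6]{LLL})} The categories $(q^*)^{-1}\cP_\tau(\phi)$ form a slicing of $D^b(\PP^N)$.
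\end{enumerate}
\end{thm}

By (2), the family on $\EE^N$ is invariant under translations and under automorphisms of $k$, and $\otimes H$ takes $\sigma_\tau$ to $\sigma_{\tau+1}$. We equip $\PP^N$ with the family given by (4). The second part of the next lemma is a form of the quadratic inequalities in \cite{Liu}.

\begin{lemma}\label{lem:EN}
\begin{enumerate}
\item Let $u\colon\EE^N\to\EE^N$ be the $N$-th power of an isogeny of $\EE$ of degree $e$. Then $u^*\cP_\tau(\phi)\subset\cP_{e\tau}(\phi)$.
\item The families on $\EE^N$ and $\PP^N$ satisfy $(I_N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The relative dualizing sheaf of $u$ is trivial, so $u_*$ is left adjoint to $u^*$. The object $u^*u_*G$ is an iterated extension of translates of $G$. By Lemma~\ref{lem:induce}, $(u^*)^{-1}\cP_{e\tau}$ is a slicing. It is compatible with $Z_{e\tau}\circ u^*=e^NZ_\tau$, and points have phase $0$. So it equals $\cP_\tau$ by Theorem~\ref{thm:known}(2).

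(2) Let $G\in\cP_\tau(\phi)$. By (1) and Theorem~\ref{thm:known}(3), we have $G\in\cP_{\tau-1/e}(\geq\phi)$. Letting $e\to\infty$ gives $\Im f_\infty(\tau)\leq 0$ for the polynomial $Z(G)$.

Let $t\in\QQ$. The autoequivalences of $D^b(\EE)$ act on rank and degree through all of $\mathrm{SL}_2(\mathbb{Z})$. The $N$-th exterior tensor power of a suitable one is an autoequivalence $\Phi$ of $D^b(\EE^N)$ such that
\begin{align*}
Z_{\tilde\tau}(\Phi G)=c\,(t-\tau)^{-N}Z_\tau(G),\qquad \tilde\tau=\alpha+\frac{\beta}{t-\tau},
\end{align*}
for real constants $c\neq 0$, $\alpha$, and $\beta>0$. By Theorem~\ref{thm:known}(2), $\Phi(\sigma_\tau)$ and $\sigma_{\tilde\tau}$ differ by the action of $\CC$. Hence $\Phi G$ is $\sigma_{\tilde\tau}$-semistable. The inequality $\Im f_\infty(\tilde\tau)\leq 0$ for $Z(\Phi G)$ is the inequality $\Im f_t(\tau)\leq 0$ for $Z(G)$. By continuity, the latter holds for all real $t$.
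\end{proof}

\subsection{The Mukai central charge}
Let $\pi\colon X\to B$ be an exact Lagrangian fibration over $k$. In the rest of this section and in Section~\ref{sec:quant}, we fix a closed embedding $X\subset\PP^N\times\mathbb{A}^{N'}$ and take $L=\cO(1)$. The projection $\iota\colon X\to\PP^N$ is affine, and $D_c(X)$ is the preimage of $D^b(\PP^N)$ under $\iota_*\colon D_{\rm qc}(X)\to D_{\rm qc}(\PP^N)$.

We restrict the family on $\PP^N$ as in \cite{Li}. The sheaf $\cO_X$ has a finite resolution on $\PP^N\times\mathbb{A}^{N'}$ by sums of line bundles $\cO(-j)$, starting with $\cO$. Thus $\iota_*\iota^*G$ is an iterated extension of direct sums of $G$ and of finitely many objects $G(-j)[i]$ with $i\geq 1$. By Lemma~\ref{lem:lip}, the assumption of Lemma~\ref{lem:induce} holds for $\Im\tau\gg 0$. We obtain a family $\sigma^\flat_\tau$ on $D_c(X)$, for which $E$ is semistable if and only if $q^*\iota_*E$ is. Its central charge is $Z^\kappa$ for the rank one class $\kappa=\iota^*q_*\cO/\deg q$.

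We write $m^\flat$ for its mass. The estimates of Lemma~\ref{lem:lip} pass from $\EE^N$ to $\sigma^\flat$. In particular, both parts of Lemma~\ref{lem:tensor} apply to it.

\begin{lemma}\label{lem:rank}
If $x\in K_0(X)_\QQ$ has rank zero, then $\|Z^x(E)\|_\tau=o(1)\,m^\flat_\tau(E)$.
\end{lemma}

\begin{proof}
By the mass estimate in Lemma~\ref{lem:lip} and the Cauchy estimates, it is enough to bound $|Z^x_\tau(E)|$. We may assume that $E$ is semistable. Since $\kappa$ is a unit, we may write $x=\kappa y$, and we may assume that $y$ is an integral class.

Take any sequence of $\sigma^\flat_{\tau_i}$-semistable objects $E_i$ with $\Im\tau_i\to\infty$, and a non-principal ultrafilter. For $z\in K_0(X)$, set
\begin{align*}
\ell(z):=\lim_i Z^{\kappa z}_{\tau_i}(E_i)/Z^\kappa_{\tau_i}(E_i).
\end{align*}
We need to show that $\ell(y)=0$. By Lemma~\ref{lem:tensor}, the limit is finite, and $\ell(V)\in\mathbb{R}_{\geq 0}$ for any vector bundle $V$. We have $\ell(\cO)=1$. Lemma~\ref{lem:lip} gives $|Z^\kappa_{\tau-1}(G)-Z^\kappa_\tau(G)|=o(1)\,m^\flat_\tau(G)$. Taking $G=E_i\otimes V$, we see that $\ell$ vanishes on the ideal generated by $[L]-1$.

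Let $j\in\mathbb{Z}$. Modulo this ideal, the class $2n+jy$ can be written as $[V]-e$, where $V$ is a globally generated bundle of rank $e+2n$ and $e\geq 0$. Since $\dim X=2n$, a general set of $e$ sections spans a trivial subbundle of $V$. So $2n+jy$ is congruent to the class of a vector bundle, and $2n+j\ell(y)\geq 0$. As $j$ is arbitrary, $\ell(y)=0$.
\end{proof}

\begin{prop}\label{prop:large}
For $\Im\tau\gg 0$, there is a unique family $\sigma_\tau$ on $D_c(X)$ with central charge $Z_\tau$ and $d(\sigma_\tau,\sigma^\flat_\tau)=o(1)$. The functor $\otimes L$ takes $\sigma_\tau$ to $\sigma_{\tau+1}$, tensoring with any vector bundle is asymptotically exact, and points are semistable of phase $0$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:rank} to $\gamma-\kappa$. It shows that $\sigma^\flat_\tau$ has the support property for the pair of polynomials $(Z^\kappa,Z)$, and that (S2) applies to the change from $Z^\kappa_\tau$ to $Z_\tau$. This gives $\sigma_\tau$. Uniqueness, continuity, and the assertion on $\otimes L$ follow from (S1). Asymptotic exactness is inherited from $\sigma^\flat$.

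If $E$ is $\sigma_\tau$-semistable, its phases for $\sigma^\flat_\tau$ lie in an interval of length $o(1)$. Hence
\begin{align}\label{eq:masscomp}
m^\flat_\tau(E)=(1+o(1))|Z_\tau(E)|,\qquad \|Z(E)\|_\tau\leq\mathrm{const}\cdot|Z_\tau(E)|.
\end{align}
A point $\cO_x$ is $\sigma^\flat_\tau$-semistable of phase $0$. Its HN factors $G$ for $\sigma_\tau$ thus have phases $o(1)$ and satisfy $|Z_\tau(G)|\leq 1+o(1)$. The coefficients of $Z(G)$ have bounded denominators, so \eqref{eq:masscomp} forces $Z(G)$ to be constant for $\Im\tau\gg 0$. Then $G$ has phase $0$.
\end{proof}

\subsection{Linear projections and Frobenius}
We next improve the disc $\Delta_N$ to $\Delta_n$, asymptotically.

\begin{prop}\label{prop:asympBG}
Fix $b\in B$. For $\sigma_\tau$-semistable objects $E\in D_b(X)$, the distance from $\Im\tau\cdot Z'_\tau(E)/Z_\tau(E)$ to $\Delta_n$ is $o(1)$.
\end{prop}

\begin{proof}
\textit{Step 1. There is a linear embedding $j\colon\PP^n\to\PP^N$ such that $j_*$ is asymptotically exact.} By iteration, it is enough to treat the hyperplane $j\colon\PP^{N-1}\to\PP^N$ of divisors containing a fixed general point of $\PP^1$. Its preimage under $q$ is a reduced divisor whose components $i_\alpha\colon\EE^{N-1}\to\EE^N$ map to $\PP^{N-1}$ by $q$. By flat base change, $q^*j_*G$ is an iterated extension of objects $i_{\alpha*}(q^*G\otimes L_\alpha)$, for fixed line bundles $L_\alpha$. By Lemma~\ref{lem:tensor}, Lemma~\ref{lem:induce} applies to $i_{\alpha*}$ for $\Im\tau\gg 0$. By Theorem~\ref{thm:known}(2), $i_{\alpha*}$ then preserves semistable objects and their phases. The claim follows from Lemma~\ref{lem:tensor}.

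\smallskip
\textit{Step 2.} Choose coordinates such that $j(\PP^n)=\{x_{n+1}=\dots=x_N=0\}$, and such that $\{x_0=\dots=x_n=0\}$ is disjoint from $X_b$. Then $\mu=(x_0:\dots:x_n)$ is a morphism to $\PP^n$ near $X_b$. Let $Y=\pi^{-1}(\Spec\cO_B/\mathfrak{m}_b^e)$. Every object of $D_b(X)$ is the push-forward of an object of $D^b(Y)$ for some $e$, and we define phases on $D^b(Y)$ by pushing forward to $X$. We claim that for $E\in D^b(Y)$,
\begin{align}\label{eq:proj}
\phi^-(\mu_*E)-o(1)\leq\phi^-(E),\qquad \phi^+(E)\leq\phi^+(\mu_*E)+o(1),
\end{align}
uniformly in $e$.

Apply Theorem~\ref{thm:deform} to the trivial deformation of $\PP^N$ over $k[[s]]$. Let $\lambda\in\mathrm{PGL}_{N+1}(K)$ multiply $x_{n+1},\dots,x_N$ by $s$. The morphism $\lambda\circ\iota$ extends to $Y\times\Spec k[[s]]$, with special fiber $j\circ\mu$. So $\lambda_*(\iota_*E)_K$ has a lattice with reduction $j_*\mu_*E$. A connected algebraic group of automorphisms preserves every numerical stability condition \cite[Theorem~3.5.1]{Po}, so $\lambda$ preserves the stability condition on $\PP^N_{\overline K}$. Hence $\lambda_*(\iota_*E)_K$ has the same phases as $\iota_*E$. Now \eqref{eq:proj} follows from \eqref{eq:semicont} and Step~1.

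\smallskip
\textit{Step 3. The reverse inequalities also hold.} The map $\mu\colon Y\to\PP^n$ is finite, and it is flat because $Y$ is Cohen--Macaulay of pure dimension $n$. Since $\pi$ is flat, $\mu_*\cO_Y$ is an iterated extension of copies of the fixed vector bundle $V=\mu_*\cO_{X_b}$.

Let $A$ be the first HN factor of $\mu_*E$. The object $\mu_*\mu^*A$ is an iterated extension of copies of $A\otimes V$. By Lemma~\ref{lem:tensor} and \eqref{eq:proj}, we have $\phi^-(\mu^*A)\geq\phi(A)-o(1)$. The adjoint map $\mu^*A\to E$ is non-zero in $D_b(X)$, since its push-forward to $\PP^n$ is non-zero. Therefore $\phi^+(E)\geq\phi^+(\mu_*E)-o(1)$. The same argument with the last HN factor, $\mu^!$, and $V^\vee$ gives $\phi^-(E)\leq\phi^-(\mu_*E)+o(1)$.

\smallskip
\textit{Step 4.} Let $E$ be $\sigma_\tau$-semistable. By Step~3, the phases of the HN factors of $\mu_*E$ lie in an interval of length $o(1)$. Each factor satisfies $(I_n)$ by Lemma~\ref{lem:EN}. Since $\Delta_n$ is convex and bounded, the assertion of the proposition holds for the polynomial of $\mu_*E$. Up to a positive constant, this polynomial is $Z^{\kappa'}(E)$, where $\kappa'$ is a fixed rank one polynomial in $[L]$. By Lemma~\ref{lem:rank} and \eqref{eq:masscomp}, we have $\|Z(E)-Z^{\kappa'}(E)\|_\tau=o(1)|Z_\tau(E)|$, which finishes the proof.
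\end{proof}

Suppose now that $k$ has characteristic $p$. Let $F\colon X\to X'$ be the relative Frobenius morphism. A prime will denote the base change along the Frobenius of $k$. As this is an automorphism of $k$, the schemes $X'$ and $X$ are isomorphic. We write $\sigma'_\tau$ for the family on $X'$ transported from $\sigma_\tau$. By Theorem~\ref{thm:known}(2), it is the family of Proposition~\ref{prop:large} for $X'$.

\begin{lemma}\label{lem:frob}
The functor $F_*$ is asymptotically exact from the family $\sigma_{p\tau}$ to the family $\sigma'_\tau$.
\end{lemma}

\begin{proof}
It is enough to prove this for $\PP^N$. The map $q$ is defined over $\mathbb{F}_p$, so it commutes with Frobenius, which is an isogeny of degree $p$ on $\EE$. By Lemma~\ref{lem:EN}(1), the phases of $F_*G$ at $\tau$ are those of $F^*F_*G$ at $p\tau$. The latter is an iterated extension of the objects $G\otimes I^i/I^{i+1}$, where $I$ is the nilpotent ideal of the diagonal in the fiber product of $F$ with itself. The sheaves $I^i/I^{i+1}$ are the truncated symmetric powers of $\Omega^1$. They are locally free, so Lemma~\ref{lem:tensor} applies.
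\end{proof}

\section{Rescaling the volume by quantization}\label{sec:quant}
In this section, $k$ has characteristic $p>2$, and we assume that
\begin{align}\label{eq:tf}
H^2(X,\cO_X)\ \text{ is a torsion-free }\cO(B)\text{-module}.
\end{align}
We fix $b\in B$, and extend the family on $D_b(X)$ to all of $\HH$.

\subsection{A family of Azumaya algebras}
The crystalline differential operators on $X$ form an Azumaya algebra of degree $p^{2n}$ on $T^*X'$, see \cite[Theorem~2.2.3]{BMR}. Let $\mathcal{B}$ be its pull-back along the map $X'\times\mathbb{A}^1\to T^*X'$ given by the one-form $c^p\eta'$, where $c$ is the coordinate on $\mathbb{A}^1$. Explicitly, we impose the relations
\begin{align}\label{eq:pcurv}
\xi^p-\xi^{[p]}=c^p\,\eta(\xi)^p
\end{align}
for vector fields $\xi$. At $c=0$, the algebra $\mathcal{B}$ is $\mathcal{E}nd(F_*\cO_X)$.

\begin{lemma}\label{lem:split}
There is a finite extension $K$ of $k((c^{-1}))$ with the following property. The algebra $\mathcal{B}_K$ is split by a vector bundle $V$ on $X'_K\times_{B'_K}\Spec\widehat\cO_{B'_K,b'}$, and
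\begin{align*}
\chi(G\otimes V)=\chi(G\otimes F_*\cO_X)\quad\text{for all }G\in D_{b'}(X'_K).
\end{align*}
The same then holds for any finite extension of $K$.
\end{lemma}

\begin{proof}
We first show that the splitting bundle $F_*\cO_X$ lifts to all orders in $c$. The obstruction to lifting a splitting from $k[c]/c^e$ to $k[c]/c^{e+1}$ lies in $H^2(X',\cO)$. Let $J$ be the geometric generic fiber of $\pi$, so that its Frobenius twist $J'$ is a geometric generic fiber of $X'$. By \eqref{eq:tf}, it is enough to show that the obstruction vanishes on $J'$.

By \cite[Proposition~3.7]{BB}, the restriction of $\mathcal{B}$ to $J'$ is Morita equivalent to the algebra defined in the same way from $J$ and $\eta|_J$. This algebra is split by any line bundle on $J$ with a flat connection of $p$-curvature $c^p(\eta|_J)'$. Let $J^\natural$ be the universal vector extension of $\operatorname{Pic}^0(J)$, which parametrizes line bundles with flat connection. It is smooth of dimension $2n$. The $p$-curvature is a homomorphism
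\begin{align*}
J^\natural\to H^0(J',\Omega^1)
\end{align*}
whose kernel is $\operatorname{Pic}^0(J')$ by Cartier descent. Thus it is smooth and surjective. It follows that $\mathcal{B}$ is split on $J'$ modulo $c^{e+1}$. Two splittings modulo $c^e$ differ by a line bundle, and line bundles lift because $\operatorname{Pic}(J')$ is smooth. So every splitting on $J'$ lifts, and the obstruction vanishes.

By the Grothendieck existence theorem, $\mathcal{B}$ is split over the complete local ring of $B'\times\mathbb{A}^1$ at $(b',0)$. By Artin approximation, it is split over an \'etale neighborhood $(U,u)$ of $(b',0)$, by a bundle $V$ which agrees with $F_*\cO_X$ on the fiber over $u$.

Let $T$ be the connected component of $U\times_{B'}\{b'\}$ containing $u$. It is a curve \'etale over $\mathbb{A}^1$. Choose $K$ containing its function field, compatibly with $c$. The resulting $K$-point of $U\times_{\mathbb{A}^1}\Spec K$ has the same complete local ring as $b'\in B'_K$, which gives the required splitting. The restrictions of $V$ and $F_*\cO_X$ to $(X'_{b'})_K$ belong to one family of bundles over the connected curve $T_K$. This proves the equality of Euler characteristics for sheaves on the fiber, and hence for all $G$.
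\end{proof}

\subsection{An order which degenerates to $X$}
Enlarge $K$ so that $c=h^{-2}$ for some $h\in K$. Let $R=k[[s]]$ be the ring of integers of $K$. Then $h\in sR$. Let $\Lambda\subset\mathcal{B}_K$ be the $\cO_{X'_R}$-subalgebra generated by $\cO_X$ and the elements
\begin{align*}
v_\xi:=h\xi-h^{-1}\eta(\xi)=h\big(\xi-c\,\eta(\xi)\big).
\end{align*}

\begin{lemma}\label{lem:order}
The algebra $\Lambda$ is locally free of finite rank over $X'_R$, and $\Lambda[1/s]=\mathcal{B}_K$. There is a vector bundle $\bS$ on $X$ with $\Lambda/s\cong F_*\mathcal{E}nd(\bS)$. In $K_0(X)_\QQ$, we have
\begin{align}\label{eq:Kid}
[F^*F_*\cO_X]=[\bS]^2,\qquad F^*\gamma'=p^{-n}[\bS]\,\gamma.
\end{align}
\end{lemma}

\begin{proof}
Let $\omega=d\eta$. For a function $f$, we compute
\begin{align*}
[v_\xi,f]=h\,\xi(f),\qquad [v_\xi,v_\zeta]=h\,v_{[\xi,\zeta]}-\omega(\xi,\zeta).
\end{align*}
Jacobson's formula $(\xi+f)^p=\xi^p+f^p+\xi^{p-1}(f)$ and \eqref{eq:pcurv} give
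\begin{align*}
v_\xi^p=h^p\xi^{[p]}-h^{p-2}\,\xi^{p-1}(\eta(\xi)).
\end{align*}
Take local \'etale coordinates, and let $v_i=v_{\partial_i}$, noting that $\partial_i^{[p]}=0$. By these relations, the ordered monomials in $v_1,\dots,v_{2n}$ with exponents less than $p$ span $\Lambda$ as a left $\cO_{X_R}$-module. They form a basis of $\mathcal{B}_K$, since the corresponding monomials in the $\partial_i$ do. This proves the first assertion.

Since $p>2$, the algebra $\Lambda/s$ is generated by the central subalgebra $\cO_X$ and by $T_X$, subject to
\begin{align*}
[v_\xi,v_\zeta]=-\omega(\xi,\zeta),\qquad v_\xi^p=0.
\end{align*}
It is therefore associated with the $\mathrm{Sp}_{2n}$-torsor of symplectic frames and the restricted Weyl algebra
\begin{align*}
\operatorname{End}_k\big(k[z_1,\dots,z_n]/(z_1^p,\dots,z_n^p)\big).
\end{align*}
As $\mathrm{Sp}_{2n}$ is simply connected, its action $\mathrm{Sp}_{2n}\to\mathrm{PGL}_{p^n}$ on this matrix algebra lifts to $\mathrm{SL}_{p^n}$. Let $\bS$ be the associated vector bundle.

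The maximal torus acts diagonally on the monomials in the $z_i$, and the weights sum to zero. Thus, if $\pm x_1,\dots,\pm x_n$ are the Chern roots of $T_X$, then
\begin{align*}
\ch(\bS)=\prod_{i=1}^n\ \sum_{|j|\leq(p-1)/2}e^{jx_i}=\prod_{i=1}^n\frac{\sinh(px_i/2)}{\sinh(x_i/2)},\qquad \ch(\gamma)=\prod_{i=1}^n\frac{\sinh(x_i/2)}{x_i/2}.
\end{align*}
The bundle $F^*F_*\cO_X$ is filtered by the truncated symmetric powers of $\Omega^1_X$, whose Chern characters sum to $\ch(\bS)^2$. The class $\ch(F^*\gamma')$ is obtained from $\ch(\gamma)$ by replacing $x_i$ with $px_i$. Both identities in \eqref{eq:Kid} follow, since $\ch$ identifies $K_0(X)_\QQ$ with the rational Chow ring.
\end{proof}

\subsection{The rescaling argument}

\begin{thm}\label{thm:charp}
The family of Proposition~\ref{prop:large} on $D_b(X)$ extends to a family over $\HH$ which satisfies $(I_n)$.
\end{thm}

\begin{proof}
Let $\{\Im\tau>a\}$, with $a\geq 0$, be the largest half-plane to which the family extends. The extension is unique by (S1), and $\otimes L$ still takes $\sigma_\tau$ to $\sigma_{\tau+1}$. The transported family $\sigma'_\tau$ on $D_{b'}(X')$ exists over the same half-plane.

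We apply Theorem~\ref{thm:deform} twice, with $S=\widehat\cO_{B',b'}[[s]]$ and the projective $S$-scheme $X'\times_{B'}\Spec S$. Each time we keep only the summand at the point $b'$.

For the structure sheaf, we obtain from $\sigma'_\tau$ a family $\sigma^{\rm tr}_\tau$ on $D_{b'}(X'_K)$, defined for $\Im\tau>a$.

For the algebra $\Lambda$, Lemmas~\ref{lem:order} and \ref{lem:split} identify the special category with $D_b(X)$ by $E\mapsto F_*(\bS\otimes E)$, and the generic category with $D_{b'}(X'_K)$ by $G\mapsto V\otimes G$. For a complex $M$ of modules over $\Lambda/s$ or $\Lambda[1/s]$, we use the polynomial
\begin{align*}
v_\tau(M):=\chi\big(M\otimes\gamma'\,[F_*\cO_X]^{-1}\otimes L'^{-\tau}\big).
\end{align*}
By Lemma~\ref{lem:split}, the projection formula, and \eqref{eq:Kid}, we have
\begin{align}\label{eq:rescale}
v_\tau(V\otimes G)=Z_\tau(G),\qquad v_\tau\big(F_*(\bS\otimes E)\big)=p^{-n}Z_{p\tau}(E).
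\end{align}
Hence $\sigma_{p\tau}$ deforms to a family $\sigma^{\rm qu}_\tau$ on $D_{b'}(X'_K)$ with central charge $Z_\tau$. It is defined for $\Im\tau>a/p$.

We claim that
\begin{align}\label{eq:agree}
\sigma^{\rm qu}_\tau=\sigma^{\rm tr}_\tau\quad\text{for }\Im\tau>a.
\end{align}
Let $G$ be $\sigma^{\rm qu}_\tau$-semistable of phase $\phi$. Then $V\otimes G$ has a lattice over $\Lambda$ with reduction $F_*(\bS\otimes E)$, where $E\in\cP_{p\tau}(\phi)$. By Proposition~\ref{prop:large} and Lemma~\ref{lem:frob}, this reduction has phases $\phi+o(1)$ for $\sigma'_\tau$. Forgetting the action of $\Lambda$, we get a lattice for the trivial deformation. By \eqref{eq:semicont}, $V\otimes G$ has phases $\phi+o(1)$ for $\sigma^{\rm tr}_\tau$.

The functor $\otimes L'$ is asymptotically exact for $\sigma^{\rm tr}$, again by \eqref{eq:semicont}. By Lemmas~\ref{lem:tensor} and \ref{lem:twosided}, $G$ itself has phases $\phi+o(1)$ for $\sigma^{\rm tr}_\tau$. Thus $d(\sigma^{\rm qu}_\tau,\sigma^{\rm tr}_\tau)=o(1)$, and \eqref{eq:agree} follows from (S1).

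Let $G\in D_{b'}(X')$ be $\sigma'_\tau$-semistable. By Remark~\ref{rmk:deform}(3) and \eqref{eq:agree}, $G_K$ is $\sigma^{\rm qu}_\tau$-semistable. By the definition of $\sigma^{\rm qu}$ and \eqref{eq:rescale}, there is a $\sigma_{p\tau}$-semistable object $E\in D_b(X)$ such that
\begin{align}\label{eq:key}
Z_z(G)=p^{-n}Z_{pz}(E)\quad\text{for all }z\in\CC.
\end{align}

Suppose that $a>0$. By \eqref{eq:key}, the support constant at $\tau$ is bounded by a fixed multiple of the support constant at $p\tau$. It is therefore bounded near every point of the line $\Im\tau=a$. By (S2) and periodicity, the family extends to a larger half-plane, which is a contradiction. So $a=0$.

Finally, let $\Sigma_\tau$ be the set of numbers $\Im\tau\cdot Z'_\tau(E)/Z_\tau(E)$ for $\sigma_\tau$-semistable $E\in D_b(X)$. By \eqref{eq:key}, we have $\Sigma_\tau\subset\Sigma_{p\tau}\subset\Sigma_{p^2\tau}\subset\cdots$. Proposition~\ref{prop:asympBG} now gives $\Sigma_\tau\subset\Delta_n$.
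\end{proof}

\section{Stability conditions over the complex numbers}
In this section, we prove the theorems stated in the introduction. Let $\pi\colon X\to B$ be an exact Lagrangian fibration over $\CC$, and let $L$ be ample. We fix an embedding $X\subset\PP^N\times\mathbb{A}^{N'}$ with $\cO(1)=L^e$ for some $e\geq 1$. Passing from $L$ to $L^e$ only rescales $\tau$, so Proposition~\ref{prop:large} gives a family with central charge $Z_\tau$ for $\Im\tau\gg 0$.

\subsection{Lifting from positive characteristic}

\begin{thm}\label{thm:main}
The family of Proposition~\ref{prop:large} extends uniquely to a family $\sigma_\tau$ on $D_c(X)$ over $\HH$. It satisfies $(I_n)$, and $\otimes L$ takes $\sigma_\tau$ to $\sigma_{\tau+1}$.
\end{thm}

\begin{proof}
Uniqueness follows from (S1). So does the last assertion, since $\otimes L$ is asymptotically exact. For the existence, we may thus assume that $L=\cO(1)$.

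Fix $b\in B$. The module $H^2(X,\cO_X)=H^2(X,\omega_X)$ is torsion-free over $\cO(B)$ by Koll\'ar's theorem \cite{Ko}, so it embeds in a free module of finite rank. Spread out $\pi$, $\eta$, $b$, the embedding of $X$, and this embedding of modules over a finitely generated subring $R_0\subset\CC$. After localizing, $R_0$ is smooth over $\mathbb{Z}[1/2]$. By generic flatness and base change, we may also assume that its geometric fibers are exact Lagrangian fibrations satisfying \eqref{eq:tf}.

Choose a homomorphism $R_0\to k=\overline{\mathbb{F}}_p$. Lift \'etale coordinates at this point to algebraically independent Witt vectors. This gives an embedding $R_0\subset R=W(k)$. Let $K=R[1/p]$. The fields $\overline K$ and $\CC$ are algebraically closed extensions of the countable ring $R_0$, both of the cardinality of the continuum. So they are isomorphic over $R_0$, and we may work over $\overline K$.

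Theorem~\ref{thm:charp} gives a family over $\HH$ on the special fiber. Apply Theorem~\ref{thm:deform} and Remark~\ref{rmk:deform}, taking for $S$ the complete local ring of $B_R$ at the reduction of $b$. We obtain a family over $\HH$ on $D_b(X_{\overline K})$. It satisfies $(I_n)$, because every semistable object has a semistable reduction with the same polynomial.

We compare this family with that of Proposition~\ref{prop:large}. By Theorem~\ref{thm:known}(2), the family on $\EE^N_k$ deforms to the family on $\EE^N_{\overline K}$. Let $E$ be a lattice with $E_0\in\cP_\tau(\phi)$. Then $q^*\iota_*E$ is a lattice whose reduction has phases $\phi+o(1)$. By \eqref{eq:semicont}, its generic fiber has phases $\phi+o(1)$ as well. So our family is at distance $o(1)$ from $\sigma^\flat$, and by (S1) it extends the family of Proposition~\ref{prop:large} on $D_b(X)$.

Now take the direct sum over all $b\in B$. By Lemma~\ref{lem:lip}, the support constants and the moduli of continuity are bounded independently of $b$, so we obtain a family on $D_c(X)$. It satisfies $(I_n)$ because $\Delta_n$ is convex.
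\end{proof}

\subsection{The equality case}

\begin{prop}\label{prop:extremal}
Let $E$ be $\sigma_{\tau_0}$-semistable. Equality holds in $(I_n)$ at $\tau_0$ if and only if $Z(E)$ is constant or is a multiple of $(t-\tau)^n$ for some $t\in\QQ$. In this case, $E$ is $\sigma_\tau$-semistable for all $\tau\in\HH$. Its stable factors do not depend on $\tau$, and their polynomials are positive multiples of $Z(E)$.
\end{prop}

\begin{proof}
Recall the functions $f_t$ from \eqref{def:f}, with $l=n$. For a polynomial of the stated form, one of them vanishes identically, so equality holds at every $\tau$.

Conversely, suppose that $\Im f_t(\tau_0)=0$ for $Z(E)$, where $t\in\mathbb{R}\cup\{\infty\}$. Let $G_i$ be the stable factors of $E$. The value $f_t(\tau_0)$ for $E$ is a convex combination, with positive weights, of the values for the $G_i$. By $(I_n)$, each $G_i$ thus satisfies $\Im f_t(\tau_0)=0$. Since $G_i$ remains stable near $\tau_0$, it satisfies $\Im f_t\leq 0$ there. By the open mapping theorem, $f_t$ is constant for $G_i$.

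The logarithmic derivative of a polynomial has simple poles and vanishes at infinity, so this constant is zero. Hence $Z(G_i)$ is a multiple of $(t-\tau)^n$ if $t\neq\infty$, and is constant otherwise. In the first case $t\in\QQ$, because the coefficients are rational.

The phases of the $G_i$ therefore remain equal near $\tau_0$, so $E$ is semistable near $\tau_0$ with the same stable factors. This argument applies at every point of the closed set of $\tau$ at which $E$ is semistable. That set is thus all of $\HH$.
\end{proof}

In particular, the categories $\cA_t$ defined in \eqref{intro:At} do not depend on $\tau$. Each is a Serre subcategory of a slice $\cP_\tau(\phi)$, so it is abelian of finite length.

\begin{prop}\label{prop:CM}
The category $\cA_\infty$ consists of the zero-dimensional sheaves, and points are $\sigma_\tau$-stable for all $\tau$. For $t\in\QQ$, every non-zero object of $\cA_t$ is a Cohen--Macaulay sheaf of dimension $n$.
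\end{prop}

\begin{proof}
By Propositions~\ref{prop:large} and \ref{prop:extremal}, we have $\cO_x\in\cA_\infty$ for all $x\in X$. Let $G$ be a simple object of $\cA_\infty$. Then so is $G\otimes L^j$ for any $j$. For $j\gg 0$, a section of $L^j$ gives a non-zero map $G\to G\otimes L^j$, which must be an isomorphism. Hence $G$ has finite support. Let $i_-\leq i_+$ be the lowest and highest degrees of its cohomology sheaves. There are non-zero maps $\cO_x[-i_-]\to G$ and $G\to\cO_y[-i_+]$ for some points $x,y$. Comparing phases gives $i_-\geq 0\geq i_+$. So $G$ is a zero-dimensional sheaf, which proves the first assertion.

Let $E\in\cA_t$ be non-zero, with $t\in\QQ$. As $\tau$ varies, the phase of $E$ takes every value in $(-n,0)$, while that of $\cO_x$ is $0$. Suppose that $\Hom(E,\cO_x[j])\neq 0$. Then $j\geq 0$. By Serre duality we also have $\Hom(\cO_x[j-2n],E)\neq 0$, so $j\leq n$. Thus the minimal free resolution of $E$ at any point lies in degrees $[-n,0]$. The support of $E$ has codimension at least $n$. By the acyclicity lemma of Peskine--Szpiro, $E$ is a sheaf. It has projective dimension at most $n$, so it is Cohen--Macaulay of dimension $n$.
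\end{proof}

\subsection{Limits of semihomogeneous bundles}
The smooth fibers of $\pi$ are abelian varieties. A semihomogeneous bundle $G$ of slope $t\theta$ on such a fiber has $\ch(G)=\operatorname{rank}(G)\,e^{t\theta}$ numerically. The restriction of $\td(X)$ to the fiber is trivial, so $Z(G)\in\QQ_{>0}\cdot(t-\tau)^n$.

\begin{prop}\label{prop:limit}
Let $t\in\QQ$. A simple semihomogeneous bundle of slope $t\theta$ on a smooth fiber lies in $\cA_t$.

Let $R=\CC[[s]]$, and let $\Spec R\to B$ be a morphism such that the generic fiber $X_K$ of $X_R=X\times_B\Spec R$ is smooth. Let $G$ be a vector bundle on $X_K$ such that $G_{\overline K}$ is simple and semihomogeneous of slope $t\theta$. Then $G$ extends to an $R$-flat coherent sheaf on $X_R$ whose special fiber lies in $\cA_t$. If this special fiber is stable, then the extension with this property is unique up to isomorphism.
\end{prop}

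\begin{proof}
Let $i\colon X_b\to X$ be the inclusion of a fiber. For $E\in D_b(X)$, the Koszul resolution shows that $i_*i^*E$ is an iterated extension of objects $E[j]$ with $j\geq 0$. By Lemma~\ref{lem:induce}, $\sigma_\tau$ induces a stability condition on $D^b(X_b)$, for which an object is semistable if and only if its push-forward is.

Simple semihomogeneous bundles on an abelian variety are stable for every numerical stability condition \cite[Corollary~2.16]{FLZ}. So on a smooth fiber, such a bundle of slope $t\theta$ has a shift in $\cA_t$. The shift is zero by Proposition~\ref{prop:CM}.

For the second assertion, let $b$ be the image of the closed point, and apply Theorem~\ref{thm:deform} to $X_R$ with $S=R$. We obtain a numerical stability condition on the abelian variety $X_{\overline K}$, for which $G_{\overline K}$ is stable. Hence $G$ is semistable, and it has a lattice with semistable reduction. This reduction is a shift of an object of $\cA_t$, so it is a shift of a sheaf. The lattice is then the same shift of an $R$-flat sheaf. The shift is zero because $G$ is a sheaf.

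Given a second such extension, multiply the isomorphism of generic fibers by a power of $s$, so that it extends to a morphism with non-zero reduction. If the source of this reduction is stable, it is injective in $\cA_t$. It is then an isomorphism, since both sides have the same polynomial. By Nakayama's lemma, the two extensions are isomorphic.
\end{proof}

\end{document}
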